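\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\ord}{\operatorname{ord}}
\allowdisplaybreaks

\title[The energy threshold for pair correlations]{Additive energy, GCD sums and the sharp threshold in metric pair correlation problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_N$ consist of the first $N$ terms of a sequence $\{a(x)\}_{x\ge1}$ of distinct integers. We determine how small the additive energy $E(A_N)$ has to be in order to force Poissonian pair correlations of $\{\alpha a(x)\}_{x\ge1}$ modulo one for almost all $\alpha$. Writing $\log_k$ for the $k$-fold iterated logarithm, the condition
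$$
E(A_N)\ll \frac{N^3}{\log N}\exp\left(-c\sqrt{\frac{\log_2N\,\log_4N}{\log_3N}}\right)
$$
is sufficient for every $c>2$, and for no $c<2$. This sharpens the criteria of Aistleitner, Larcher and Lewko and of Bloom and Walker. It follows from matching upper and lower bounds for the largest possible measure of the exceptional set at a single scale. These bounds also show that the pair correlations are Poissonian in the sense of convergence in measure exactly when $E(A_N)=o(N^3)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a set of $N$ integers and let $\alpha\in[0,1]$. The \emph{pair correlations} of the points $\alpha a$ modulo one, $a\in A$, are described by
$$
R_2\big([-s,s],\alpha,A\big)=\frac1N\,\#\Big\{(a,b)\in A^2:\ a\ne b,\ \|\alpha(a-b)\|\le\frac sN\Big\},
$$
where $\|y\|$ is the distance from $y$ to $\mathbb Z$. Given a sequence $\{a(x)\}_{x\ge1}$ of distinct integers, put $A_N=\{a(1),\dots,a(N)\}$. The sequence has the \emph{metric pair correlation property} if for almost all $\alpha$ we have $R_2([-s,s],\alpha,A_N)\to2s$ for every $s>0$. The limit $2s$ is the one produced by independent uniform random points, and is called \emph{Poissonian}.

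The property was established for $a(x)=x^d$, $d\ge2$, by Rudnick and Sarnak~\cite{rs}, and for lacunary sequences by Rudnick and Zaharescu~\cite{rz}. Aistleitner, Larcher and Lewko~\cite{all} found a common explanation in terms of the additive energy
$$
E(A)=\#\{(a,b,c,d)\in A^4:\ a+b=c+d\}.
$$
They proved that $E(A_N)\ll N^{3-\ve}$ is sufficient. Bloom and Walker~\cite{bw} weakened the hypothesis to $E(A_N)\ll N^3/(\log N)^C$ for a large constant $C$, and conjectured that every $C>1$ is admissible. Bera and Malavika~\cite{bm} obtained the value $C=14.71$. For sufficiently dense sequences Bloom, Chow, Gafni and Walker~\cite{bcgw} had reached $C>2$.

In the opposite direction, Bourgain showed in the appendix of~\cite{all} that $E(A_N)=o(N^3)$ is necessary but not sufficient. The primes do not have the property~\cite{walker}, and Lachmann and Technau~\cite{lt} gave counterexamples with energy of order $N^3/(\log N\log_2N\cdots\log_kN)$. Here and below $\log_k$ is the $k$-fold iterated logarithm. Such examples led the authors of~\cite{bcgw} to ask whether the property is governed by the convergence of $\sum E(A_N)/N^4$. Convergence is known not to be necessary~\cite{alt}.

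We locate the point at which an energy bound stops being sufficient. The answer involves the function
$$
\LL(x)=\exp\sqrt{\frac{\log x\,\log_3x}{\log_2x}},
$$
which describes the maximal order of GCD sums~\cite{bs1,bs2,bt}. For $x<100$ we set $\LL(x)=\LL(100)$.

\begin{theorem}\label{th1}
Let $\{a(x)\}_{x\ge1}$ be a sequence of distinct integers and put $K_N=N^3/E(A_N)$. If
\begin{equation}\label{series}
\sum_{N=1}^\infty\frac{\LL(K_N)^c}{NK_N}<\infty
\end{equation}
for some $c>2$, then the sequence has the metric pair correlation property. In particular this is the case if for some $c>2$
\begin{equation}\label{threshold}
E(A_N)\ll\frac{N^3}{(\log N)\,\LL(\log N)^c}.
\end{equation}
On the other hand, for every $c<2$ there is an increasing sequence of positive integers which satisfies~\eqref{series} and~\eqref{threshold}, and for which almost all $\alpha$ satisfy
$$
\limsup_{N\to\infty}R_2\big([-s,s],\alpha,A_N\big)=\infty\qquad\text{for all }s>0.
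$$
\end{theorem}

Theorem~\ref{th1} is a consequence of the following statement about finite sets. We write $\mes$ for Lebesgue measure on $[0,1]$.

\begin{theorem}\label{th2}
There is an absolute constant $C_0$ with the following property. Fix $s,\ve>0$. Then, as $K\to\infty$,
$$
\sup_{\substack{A\subset\mathbb Z,\ |A|=N\\ E(A)\le N^3/K}}\mes\Big\{\alpha:\ \big|R_2([-s,s],\alpha,A)-2s\big|>\ve\Big\}=\frac{\LL(K)^{2+o(1)}}{K},
$$
uniformly for $N\ge\exp\big((\log K)^{C_0}\big)$.
\end{theorem}

The exponent $2$ arises as follows. As in~\cite{all}, the variance of $R_2$ leads to a GCD sum over the difference set of $A$. By a theorem of de la Bret\`eche and Tenenbaum~\cite{bt}, a GCD sum over $M$ integers exceeds its diagonal by a factor of at most $\LL(M)^{2\sqrt2+o(1)}$. We show that, after a truncation, the sum in our problem obeys this bound with $M=\sqrt K$, however large $A$ may be. The extremal sets are unions of about $\sqrt K$ arithmetic progressions whose steps have a large GCD sum.

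Several ideas are borrowed. The truncation is a variant of Schmidt's device of discarding fractions with a large common factor, which was brought to this problem in~\cite{bcgw}; see~\cite{hm} for a recent relative. The random Euler product comes from Lewko and Radziwi{\l}{\l}~\cite{lr}, and its combination with an incidence bound from~\cite{bw}. These tools give us only a preliminary estimate. To reach the exact exponent we add Sanders' structure theorem~\cite{sanders}, Bukh's theorem on sums of dilates~\cite{bukh}, and the positive definiteness of the representation function. The lower bound adapts the constructions in~\cite{bs2,bt}.

We do not decide the endpoint $c=2$, and we do not treat the Hausdorff dimension estimate of~\cite{all}.

\section{Applications}

Since $\LL(\log N)=(\log N)^{o(1)}$, Theorem~\ref{th1} contains the conjecture of Bloom and Walker. For example, $a(x)=\lfloor x(\log x)^\kappa\rfloor$ satisfies $E(A_N)\ll N^3/(\log N)^{\kappa-1}$ by a result of Garaev quoted in~\cite{bm}. Hence it has the metric pair correlation property for every $\kappa>2$, where~\cite{bm} required $\kappa\ge15.71$. Since $\LL(\log N)$ grows faster than every power of $\log_2N$, the second part of Theorem~\ref{th1} shows that the convergence of $\sum E(A_N)/N^4$ is not sufficient. The series~\eqref{series} is the corrected form of this test, and it requires no regularity of $E(A_N)$.

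Problem 2 of~\cite{all} asked whether $E(A_N)=o(N^3)$ implies convergence almost everywhere, and was answered negatively by Bourgain. For convergence in measure the answer is positive.

\begin{corollary}
We have $R_2([-s,s],\alpha,A_N)\to2s$ in measure for every $s>0$ if and only if $E(A_N)=o(N^3)$.
\end{corollary}

\begin{proof}
For sufficiency apply Theorem~\ref{th2} with $K=\min(K_N,\log N)$. Necessity is in Bourgain's appendix to~\cite{all}. It is shown there that for each $c>0$ there are $s,\delta>0$ such that $E(A_N)>cN^3$ forces $R_2([-s,s],\alpha,A_N)\le2s-\delta$ on a set of measure at least $\delta$.
\end{proof}

\section{Preliminary results}

Throughout, $K$ is sufficiently large, $p$ is a prime, $(m,n)$ is a greatest common divisor, and $e(\theta)=e^{2\pi i\theta}$. Implied constants are absolute unless indicated otherwise. For a nonzero rational $z=\pm a/b$ in lowest terms we put
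$$
H(z)=\max(a,b),\qquad t(z)=(ab)^{-1/2},\qquad \Omega(z)=\sum_p|\ord_pz|.
$$
Thus $1/H(z)\le t(z)$ and $t(m/n)=(m,n)/\sqrt{mn}$. We call $z$ $Y$-smooth if $ab$ has no prime factor above $Y$. We write $kB$ for a $k$-fold sumset and $k\cdot B$ for a dilate. For $v\in\mathbb Q$ let $r_A(v)$ be the number of $(a,b)\in A^2$ with $a-b=v$. Functions on $\mathbb N=\{1,2,\dots\}$ are extended by zero to the positive rationals, and for a finitely supported $g$ on $\mathbb N$ we set
$$
\gamma_g(z)=\sum_{v\ge1}g(v)g(zv).
$$
If $b$ runs over the integers composed of a given set of at most $Y$ primes, where $Y\ge100$, then Rankin's trick gives
\begin{equation}\label{rankin}
\sum_{b>U}\frac1b\le U^{-1/\log Y}\sum_bb^{-1+1/\log Y}\le U^{-1/\log Y}(\log Y)^{O(1)}.
\end{equation}

The first lemma is~\cite[Th\'eor\`eme 1.1]{bt}, with coefficients inserted by means of~\cite[Theorem 5]{abs}. The quadratic form in it is positive definite.

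\begin{lemma}\label{lem:gcd}
For distinct positive integers $m_1,\dots,m_M$ and real $b_1,\dots,b_M$,
$$
\sum_{i,j}b_ib_j\,t(m_i/m_j)\le\LL(M)^{2\sqrt2+o(1)}\sum_ib_i^2\qquad(M\to\infty).
$$
\end{lemma}

Next we collect what we need from additive combinatorics. A \emph{proper progression} of rank $d$ is a set $\{x+\sum_{i\le d}n_im_i:\ 0\le n_i<\ell_i\}$ of integers in which all the sums are distinct.

\begin{lemma}\label{lem:add}
Let $B\subset\mathbb Z$ be finite and nonempty, and let $\kappa\ge100$.
\begin{enumerate}[a)]
\item If $E(B)\ge|B|^3/\kappa$, then some $B'\subset B$ satisfies $|B'|\ge\kappa^{-O(1)}|B|$ and $|B'+B'|\le\kappa^{O(1)}|B'|$.
\item If $|B+B|\le\kappa|B|$, then $|kB-lB|\le\kappa^{k+l}|B|$.
\item If $|B+B|\le\kappa|B|$, then $2B-2B$ contains a proper progression of rank $O((\log\kappa)^6)$ and size at least $\exp(-O((\log\kappa)^6\log_2\kappa))|B|$.
\item For fixed coprime $a,b\ge1$ we have $|a\cdot B+b\cdot B|\ge(a+b-o(1))|B|$ as $|B|\to\infty$.
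\item For every finite set $Z$ of positive rationals,
$$\sum_{z\in Z}\sum_{v\ge1}r_B(v)r_B(zv)\ll|B|^3|Z|^{1/2}.$$
\end{enumerate}
\end{lemma}

Parts a) and b) are the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality, see~\cite{tv}. Part c) is~\cite[Theorem 1.1]{sanders}. Part d) is due to Bukh~\cite{bukh}; see also~\cite{bsh}. Part e) is a consequence of the Szemer\'edi--Trotter theorem which is proved in~\cite[Section 3]{bw}, following~\cite{mrs}.

We need d) with uniformity in $a$ and $b$. In the presence of a long arithmetic progression this can be obtained by scaling.

\begin{lemma}\label{lem:dil}
Suppose that $|B+B|\le\kappa|B|$, that $z$ is a nonzero rational, and that $2B-2B$ contains an arithmetic progression with $2H(z)+1$ terms. Then
$$
\#\{v\in2B-2B:\ zv\in2B-2B\}\le\kappa^{18}|B|/H(z).
$$
\end{lemma}

\begin{proof}
By symmetry we may take $z=a/b>0$ in lowest terms. Let $\mathcal P$ be the progression and $m\ge1$ its step, and put $J_u=m\cdot\{0,\dots,u-1\}$. If $(u,m)=1$, then $B_u=u\cdot B+J_u$ has $u|B|$ elements, and
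$$
a\cdot B_u+b\cdot B_u\subset u\cdot\big(a\cdot B+b\cdot B+J_{a+b}\big)+J_u.
$$
Letting $u\to\infty$ in Lemma~\ref{lem:add} d), we find $|a\cdot B+b\cdot B+J_{a+b}|\ge(a+b)|B|$. Every integer in $[0,a+b)$ is of the form $ia+jb$ with $|i|,|j|\le H(z)$, so $a\cdot\mathcal P+b\cdot\mathcal P$ contains a translate of $J_{a+b}$. Hence $V=3B-2B$ satisfies $|a\cdot V+b\cdot V|\ge(a+b)|B|$.

Let $R$ be the number to be estimated. Since $ay+by'=a(y+v)+b(y'-zv)$, each element of $a\cdot V+b\cdot V$ has at least $R$ representations with both variables in $5B-4B$. Therefore $R(a+b)|B|\le|5B-4B|^2\le\kappa^{18}|B|^2$.
\end{proof}

For $0<\rho<1/2$ let $\chi_{\xi,\rho}$ be the indicator function of $\{\alpha:\|\alpha-\xi\|\le\rho\}$. The following overlap estimate is classical, compare~\cite[Section 3]{bcgw}.

\begin{lemma}\label{lem:overlap}
For $v,w\in\mathbb N$ we have
$$
\sum_{\substack{0\le u<v,\ 0\le u'<w\\ u/v\ne u'/w}}\int_0^1\chi_{u/v,\rho}\,\chi_{u'/w,\rho'}\,d\alpha\le4vw\rho\rho'.
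$$
\end{lemma}

\begin{proof}
Let $\psi=1_{[-\rho,\rho]}*1_{[-\rho',\rho']}$. Modulo one, $u/v-u'/w$ runs $(v,w)$ times through the multiples of $(v,w)/(vw)$. So the sum is at most $(v,w)\sum_{k\ne0}\psi\big(k(v,w)/(vw)\big)$. As $\psi$ is even and nonincreasing on $[0,\infty)$, this is at most $vw\int\psi$.
\end{proof}

Let $X(p)$ be independent and uniformly distributed on the unit circle, and extend $X$ multiplicatively to the positive rationals. For a finite set $I$ of primes put
$$
\Lambda_I=\sum_{p\in I}\frac{X(p)+\overline{X(p)}}{\sqrt p},\qquad
\zeta_Y=\prod_{p\le Y}\Big(1-\frac{X(p)}{\sqrt p}\Big)^{-1},\qquad
\widehat g=\sum_vg(v)X(v),
$$
and write $\Lambda_Y$ when $I$ consists of the primes up to $Y$. We have $\EE X(z)|\widehat g|^2=\gamma_g(z)$ and $\EE e^{\lambda\Lambda_Y}\le\exp(\lambda^2\sum_{p\le Y}1/p)$. Moreover, for $Y\ge100$,
\begin{equation}\label{zeta}
0\le\sum_{z\ Y\text{-smooth}}t(z)X(z)=|\zeta_Y|^2\prod_{p\le Y}\Big(1-\frac1p\Big)\le|\zeta_Y|^2\le(\log Y)^{O(1)}e^{\Lambda_Y}.
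\end{equation}
Here and below, sums over $z$ run over positive rationals. The next lemma is a form of the argument in~\cite{bw} which loses no factor depending on $N$.

\begin{lemma}\label{lem:crude}
Let $|A|=N$, and let $g$ be a function on $\mathbb N$ with $0\le g\le r_A/N$ and $\sum g(v)^2\le N/K$. If $100\le Y\le\exp((\log K)^{20})$, then
$$
\EE\,e^{3\Lambda_Y}|\widehat g|^2\le\frac NK\exp\big((\log K)^{3/5}\big).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:add} e) the $k$-th largest value of $\gamma_g$ is $O(N/\sqrt k)$. Hence $\sum_{H(z)\le U}\gamma_g(z)^2\ll N^2\log2U$. With $\beta=1/\log Y$, partial summation gives
$$
\sum_z\gamma_g(z)^2t(z)^{2\beta}\le\sum_z\gamma_g(z)^2H(z)^{-\beta}\ll N^2\log Y.
$$
Write $e^{\lambda\Lambda_Y}=\sum_zc_\lambda(z)X(z)$, the sum being over $Y$-smooth $z$. Each $c_\lambda(z)$ is a power series in $\lambda$ with nonnegative coefficients and no terms of degree below $\Omega(z)$. Thus $c_\lambda(z)\le e^{-\Omega(z)}c_{e\lambda}(z)\le t(z)^\beta c_{e\lambda}(z)$. For $\lambda\ge3$ the Cauchy--Schwarz inequality and Parseval's identity now yield
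$$
\EE\,e^{\lambda\Lambda_Y}|\widehat g|^2\ll N(\log Y)^{1/2}\big(\EE\,e^{2e\lambda\Lambda_Y}\big)^{1/2}\le N(\log Y)^{O(\lambda^2)}.
$$
By H\"older's inequality $\EE\,e^{3\Lambda_Y}|\widehat g|^2\le(N/K)K^{3/\lambda}(\log Y)^{O(\lambda)}$. Take $\lambda=\sqrt{\log K}$.
\end{proof}

\section{The structure of the popular differences}

We associate with $K$ the parameters
$$
d=\lceil(\log K)^7\rceil,\qquad T=e^{d^2}.
$$
The following lemma makes no assumption on the energy of $A$.

\begin{lemma}\label{lem:str}
Let $A$ be a set of $N$ integers and $S_0=\{v\in\mathbb N:r_A(v)\ge N/K^2\}$. There are at most $K^{O(1)}$ disjoint sets $B_j\subset A$, with union $A'$, and a set $S\subset S_0$ such that the following hold.
\begin{enumerate}[(i)]
\item $|B_j|\ge K^{-O(1)}N$ and $|B_j+B_j|\le K^{O(1)}|B_j|$. Also $2B_j-2B_j$ contains a proper progression $\mathcal P_j$ of rank at most $d$ and size at least $e^{-d}N$.
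\item $|S_0\setminus S|\le N/K^2$, and $r_A\le2r_{A'}$ on $S$.
\item $S$ is covered by $K^{O(1)}$ translates of the sets $B_j-B_j$.
\item The $T$-smooth parts of the elements of $S$ take at most $\exp(2d^5)$ values.
\item For $v\in S$ let $\mathcal B(v)$ be the set of all integers $b>T$ of the form $v/(v,w)$ with $w\in S$. Then $\sum_{b\in\mathcal B(v)}1/b\le K^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as the remaining part $A''$ of $A$ has energy above $N^3/K^{20}$, it has at least $N/K^7$ elements, and we remove from it a set $B_j$ given by Lemma~\ref{lem:add} a). This stops after $K^{O(1)}$ steps, and Lemma~\ref{lem:add} c) gives (i). At the end
$$
\sum_v\big(r_A(v)-r_{A'}(v)\big)^2\le4\sqrt{E(A)E(A'')}\le4N^3/K^{10}.
$$
So at most $16N/K^6$ elements of $S_0$ have $r_A>2r_{A'}$. Let $S_1$ consist of the others.

For every $v\in S_1$ there is a $j$ with $|A\cap(v+B_j)|\ge K^{-O(1)}N$. Among the $v$ belonging to a given $j$, choose a maximal family for which the sets $v+B_j$ are disjoint. It has $K^{O(1)}$ members, and the corresponding translates of $B_j-B_j$ contain all these $v$. Thus (iii) holds for $S_1$. By Ruzsa's covering lemma $B_j-B_j$ is covered by $K^{O(1)}e^d$ translates of $\mathcal P_j-\mathcal P_j$, which in turn is covered by $2^d$ translates of $\mathcal P_j$. Hence $S_1$ is covered by at most $e^{2d}$ proper progressions of rank at most $d$, whose sizes add up to at most $e^{2d}N$.

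Let $\mathcal P=\{x+\sum n_im_i:0\le n_i<\ell_i\}$ be one of them, let $Y\in\{T,T^2,T^4,\dots\}$, and put $\ell=Y^{\log Y}$. Call an index $i$ \emph{short} if $\ell_i<\ell$, and \emph{long} otherwise. Fixing the short coordinates splits $\mathcal P$ into at most $\ell^d$ cells. For $0\ne w\in\mathcal P$ put $w^\flat=x+\sum_{i\text{ short}}n_im_i$, and let $q(w)$ be the greatest common divisor of $w^\flat$ and the long steps $m_i$. It depends only on the cell of $w$.

Let $b\le\ell$. On a cell, $b\mid w/q(w)$ is a linear congruence in the long coordinates whose coefficients, including the constant term, have no common factor. It therefore holds on at most a proportion $1/b$ of any cube of side $b$, and so on at most a proportion $2^d/b$ of the cell. If the $Y$-smooth part of $w/q(w)$ exceeds $\ell$, then $w/q(w)$ has a $Y$-smooth divisor in $(\ell/Y,\ell]$. By~\eqref{rankin} the number of such $w\in\mathcal P$ is at most
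$$
2^dY^{-1}(\log Y)^{O(1)}|\mathcal P|\le Y^{-1/2}|\mathcal P|.
$$
We obtain $S$ by removing these $w$ from $S_1$, for all $\mathcal P$ and all $Y$. At most $2e^{2d}T^{-1/2}N$ elements are lost, which proves (ii). Taking $Y=T$, we see that the number of $T$-smooth parts is at most $e^{2d}\ell^{d+1}$ with $\log\ell=d^4$. This proves (iv).

For (v) fix $v\in S$, a progression $\mathcal P$ and $Y\in\{T^2,T^4,\dots\}$. Write $b(w)=v/(v,w)$, and let $W$ be the set of $w\in S\cap\mathcal P$ with $\sqrt Y<b(w)\le Y$. Suppose that $W$ contains an element $w_0$. Choose $w_1,\dots,w_k\in W$ successively, for as long as possible, so that $w_i^\flat$ is not in the group generated by $w_0^\flat,\dots,w_{i-1}^\flat$. The subset sums of $w_1^\flat,\dots,w_k^\flat$ are distinct. Hence $2^k\le(k+1)(k\ell+1)^d$, which gives $k\le(\log Y)^3$. By maximality every $w\in W$ is a multiple of $\gcd(q(w_0),\dots,q(w_k))$.

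Now let $p\mid b(w)$ with $w\in W$. Then $p\le Y$, and $\ord_pq(w_i)\le\ord_pw<\ord_pv$ for some $i$. So $p$ divides $b(w_i)$ or the $Y$-smooth part of $w_i/q(w_i)$. These two numbers are at most $Y$ and $\ell$, respectively. Consequently all the $b(w)$, $w\in W$, are composed of one set of at most $(\log Y)^6$ primes. By~\eqref{rankin},
$$
\sum_{b\in\mathcal B(v)}\frac1b\le e^{2d}\sum_YY^{-1/(12\log_2Y)}(\log_2Y)^{O(1)}\le K^{-2}.\qedhere
$$
\end{proof}

\section{The variance estimate}

In this section the implied constants may depend on $s$, and we assume $2s<N$.

\begin{lemma}\label{lem:var}
In the setting of Lemma~\ref{lem:str}, let $h$ be the restriction of $r_A/N$ to a subset of $S_0$, and let $g=h1_S$. Put
$$
F(\alpha)=\sum_{v:\ \|v\alpha\|\le s/N}h(v),\qquad\overline F=\int_0^1F(\alpha)\,d\alpha.
$$
Then for $0<\delta\le1$
$$
\mes\{|F-\overline F|>\delta\}\ll\delta^{-2}\Big(K^{-2}+\frac{(\log K)^{O(1)}}N\,\EE\,e^{\Lambda_T}|\widehat g|^2\Big).
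$$
\end{lemma}

\begin{proof}
We have $F=\sum_vh(v)\sum_{0\le u<v}\chi_{u/v,\,s/(Nv)}$ and $\overline F=(2s/N)\sum h(v)\le s$. Let $F^*$ consist of those terms in which $v\in S$ and $u$ is divisible by no $b\in\mathcal B(v)$. Each such $b$ divides $v$, so (ii) and (v) of Lemma~\ref{lem:str} give
\begin{equation}\label{L1}
0\le F^*\le F,\qquad\int_0^1(F-F^*)\,d\alpha\ll K^{-2}.
\end{equation}
If $u/v=u'/w$, then $v/(v,w)$ divides $u$ and $w/(v,w)$ divides $u'$. For two terms of $F^*$ this forces $H(v/w)\le T$. Given $v$ and $w$ there are at most $(v,w)$ such coincidences, each with an overlap of measure $2s/(N\max(v,w))$. Using Lemma~\ref{lem:overlap} for all other pairs of terms, we obtain
$$
\int_0^1(F^*)^2\,d\alpha\le\overline F^2+\frac{2s}N\sum_{H(z)\le T}\frac{\gamma_g(z)}{H(z)}.
$$
By~\eqref{zeta} the last sum is at most $(\log K)^{O(1)}\EE\,e^{\Lambda_T}|\widehat g|^2$. Finally
$$
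\int_0^1(F^*-\overline F)^2\,d\alpha=\int_0^1(F^*)^2\,d\alpha-\overline F^2+2\overline F\int_0^1(F-F^*)\,d\alpha,
$$
and the lemma follows from~\eqref{L1} and the inequalities of Chebyshev and Markov.
\end{proof}

The main work lies in the following estimate, which is proved in Sections~\ref{sec:small} and~\ref{sec:large}.

\begin{proposition}\label{prop:gcd}
Let $|A|=N\ge\exp((\log K)^{C_0})$ and $E(A)\le N^3/K$. Let $S$ be as in Lemma~\ref{lem:str} and $g=1_Sr_A/N$. Then
$$
\EE\,e^{\Lambda_T}|\widehat g|^2\le\frac NK\,\LL(K)^{2+o(1)}.
$$
\end{proposition}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th2}]
We may assume $\ve\le1$. Let $f=r_A/N$ on $\mathbb N$ and $K^{(i)}=K^{2^i}$. Let $h_0$ be the restriction of $f$ to $\{f\ge K^{-2}\}$, and for $i\ge1$ let $h_i$ be its restriction to $\{(K^{(i)})^{-2}\le f<(K^{(i)})^{-1}\}$. The corresponding functions $F_i$ satisfy $R_2=2\sum_iF_i$ and $2\sum_i\overline F_i=2s-2s/N$.

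Apply Lemma~\ref{lem:var} to $h_i$, with $K^{(i)}$ in place of $K$ and with $\delta=2^{-i-3}\ve$. For $i=0$ we use Proposition~\ref{prop:gcd}. For $i\ge1$ we have $\sum h_i(v)^2\le N/K^{(i)}$, and we use Lemma~\ref{lem:crude} together with $e^\Lambda\le1+e^{3\Lambda}$. The measure in the theorem is therefore
$$
\ll_\ve\frac{\LL(K)^{2+o(1)}}K+\sum_{i\ge1}4^i(K^{(i)})^{-3/4}\ll\frac{\LL(K)^{2+o(1)}}K.\qedhere
$$
\end{proof}

\section{The GCD sum: small and intermediate primes}\label{sec:small}

In this section and the next we assume the hypotheses of Proposition~\ref{prop:gcd} and use the notation of Lemma~\ref{lem:str}. Let $\nu$ be the measure with density $(K/N)|\widehat g|^2$ with respect to the law of $X$. Its total mass is at most $1$, and its Fourier coefficients
$$
\gamma(z)=\int X(z)\,d\nu=\frac KN\gamma_g(z)
$$
are nonnegative. We must show that $\int e^{\Lambda_T}d\nu\le\LL(K)^{2+o(1)}$. Fix $0<\eta<1/10$, assume that $K$ is large in terms of $\eta$, and put
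$$
y=(\log K)^{1+\eta},\qquad y_1=(\log K)^{C_1},\qquad H_0=\exp\big((\log K)^{C_1+20}\big).
$$
The absolute constant $C_1\ge2$ will be chosen in Section~\ref{sec:large}, and we take $C_0=C_1+30$. Each $\mathcal P_j$ then has a side of length at least $(e^{-d}N)^{1/d}\ge3H_0$. So Lemma~\ref{lem:dil} gives
\begin{equation}\label{decay}
\#\{v\in2B_j-2B_j:\ zv\in2B_j-2B_j\}\le\frac{K^{O(1)}N}{H(z)}\qquad(H(z)\le H_0),
\end{equation}
where the exponent $O(1)$ does not depend on $C_1$.

The primes up to $y$ produce the main term.

\begin{lemma}\label{lem:small}
We have $\int e^{\Lambda_y}d\nu\le\LL(K)^{2+O(\eta)}$.
\end{lemma}

\begin{proof}
Write $\phi_B(\theta)=\sum_{b\in B}e(b\theta)$ and $\phi=\phi_{A'}$. Let $\mathcal F$ be the set of divisors of $\prod_{p\le y}p^{\lceil y\rceil}$. Since $e^{\Lambda_y}\le(\log y)^{O(1)}\prod_{p\le y}|1+X(p)/\sqrt p|^2$, the integral is at most $(\log y)^{O(1)}\sum t(z)\gamma(z)$, summed over the $y$-smooth $z$ with $|\ord_pz|\le1$ for all $p$. Each of these $z$ equals $m/m'$ for at least $|\mathcal F|/e$ pairs $m,m'\in\mathcal F$. As $r_A\le2r_{A'}$ on $S$, we conclude that
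\begin{equation}\label{orbit}
\int e^{\Lambda_y}d\nu\le\frac{K(\log y)^{O(1)}}{N^3|\mathcal F|}\int_0^1\sum_{m,m'\in\mathcal F}t(m/m')\,|\phi(m\theta)|^2|\phi(m'\theta)|^2\,d\theta.
\end{equation}
We will show that for each $\theta$ only about $\sqrt K$ values of $m$ matter. We repeatedly use
\begin{equation}\label{smooth}
\sum_{z\ y\text{-smooth}}H(z)^{-2\eta}\le\sum_{z\ y\text{-smooth}}t(z)^{2\eta}=\exp\big(O_\eta(y^{1-\eta})\big)=K^{o(1)}.
\end{equation}

Let $\Gamma_j=\{\theta:|\phi_{B_j}(\theta)|\ge|B_j|/K\}$. The elements of $\mathcal F$ are below $H_0$, so~\eqref{decay} gives
$$
\mes\{\theta:\ m\theta,m'\theta\in\Gamma_j\}\le\frac{K^4}{|B_j|^4}\sum_{mv=m'w}r_{B_j}(v)r_{B_j}(w)\le\frac{K^{O(1)}}{NH(m/m')}.
$$
Call $m\in\mathcal F$ \emph{bad} for $\theta$ if $m\theta,m'\theta\in\Gamma_j$ for some $j$ and some $m'\in\mathcal F$ with $H(m/m')>K^C$. If $C$ is a large absolute constant, then by~\eqref{smooth} each $m$ is bad on a set of $\theta$ of measure at most $1/(K^2N)$.

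Call $m$ \emph{good} for $\theta$ if it is not bad and $|\phi(m\theta)|\ge NK^{-1/2-\eta}$. Since $\phi=\sum_j\phi_{B_j}$, a good $m$ satisfies
$$
\sum_{j:\ m\theta\in\Gamma_j}|B_j|\ge NK^{-1/2-\eta}-N/K\ge\tfrac12NK^{-1/2-\eta}.
$$
For a given $j$, the ratios of the good $m$ with $m\theta\in\Gamma_j$ have height at most $K^C$. By~\eqref{smooth} there are at most $K^{2C\eta+o(1)}$ such $m$. Because $\sum|B_j|\le N$, at most $K^{1/2+O(\eta)}$ values of $m$ are good for any given $\theta$.

By positive definiteness, the double sum in~\eqref{orbit} is at most twice the same sum over the good $m,m'$ plus twice the sum over those which are not good. Lemma~\ref{lem:gcd} bounds the first sum by $\LL(K)^{2+O(\eta)}\sum_{m\in\mathcal F}|\phi(m\theta)|^4$, whose integral is at most $\LL(K)^{2+O(\eta)}|\mathcal F|N^3/K$. By~\eqref{smooth} the matrix $(t(m/m'))$ has row sums $K^{o(1)}$. Hence, by Parseval's identity, the integral of the second sum is at most
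$$
K^{o(1)}\int_0^1\sum_{m\text{ not good}}|\phi(m\theta)|^4\,d\theta\le K^{o(1)}|\mathcal F|\Big(\frac{N^3}{K^2}+\frac{N^3}{K^{1+2\eta}}\Big)\le\frac{|\mathcal F|N^3}K.\qedhere
$$
\end{proof}

For the remaining primes we prove tail bounds by the method of moments. Given a finite set $I$ of primes, put
$$
W_j=\sum_{\Omega(z)=j}\frac{\gamma(z)t(z)}{\prod_p|\ord_pz|!},
$$
where $z$ is composed of primes in $I$.

\begin{lemma}\label{lem:moment}
Let $\sigma=\max(1,\sum_{p\in I}1/p)$, and let $n\ge2$ be even. If
\begin{equation}\label{wick}
j!\,W_j\le n^{j/2}\qquad\text{for }n/2<j\le n,
\end{equation}
then $\nu\{\Lambda_I>12\sqrt{\sigma n}\}\le e^{-n}$.
\end{lemma}

\begin{proof}
Put $x=(\int\Lambda_I^n\,d\nu)^{1/n}$ and $u=\sqrt{\sigma n}$. Since $\gamma\ge0$, we have $j!W_j\le\int\Lambda_I^j\,d\nu\le x^j$ for $j\le n$. The character $X(z)$ occurs in $\Lambda_I^n$ only if $\Omega(z)=j=n-2k$ with an integer $k\ge0$. By the multinomial theorem its coefficient is then at most
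$$
\frac{n!\,t(z)}{\prod_p|\ord_pz|!}\cdot\frac{\sigma^k}{k!}.
$$
As $n!/(j!k!)\le\binom njn^k$, we obtain $x^n\le\sum_j\binom nju^{n-j}j!W_j$. If $x>u$, then $u^{n-j}j!W_j\le(ux)^{n/2}$ for all $j$: for $j\le n/2$ use $j!W_j\le x^j$, and otherwise use~\eqref{wick}. So $x\le4u$ in any case, and Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:mid}
If $I$ is the set of primes in $(y,y_1]$, then~\eqref{wick} holds for some even $n\asymp_\eta\log K/\log_2K$.
\end{lemma}

\begin{proof}
Let $n\le\log K$. For $z$ composed of primes in $I$ put
$$
w(z)=\prod_{p\in I}\Big(\frac yp\Big)^{|\ord_pz|/2}\max\Big(0,1-\frac{|\ord_pz|}{2n}\Big).
$$
This vanishes unless $H(z)\le H_0$. The function $\sum w(z)X(z)$ is a product of convolutions of Poisson and Fej\'er kernels, so it is nonnegative. Hence $h\mapsto(\sum w(z)\gamma_h(z))^{1/2}$ is a seminorm, which is monotone on nonnegative functions.

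By Lemma~\ref{lem:str} (iii), $g$ is at most a sum of $K^{O(1)}$ indicator functions $h$ of sets $\mathbb N\cap(x+B_j-B_j)$. For each of them $\gamma_h(z)\le K^{O(1)}Nt(z)$ on the support of $w$. Indeed, the difference of two integers counted by $\gamma_h(z)$ is counted in~\eqref{decay}. Thus
$$
\sum_zw(z)\gamma(z)\le K^{O(1)}\sum_zw(z)t(z)\le K^{O(1)}\prod_{p\in I}\Big(1+\frac{4\sqrt y}p\Big)\le K^{O(1)}.
$$
If $\Omega(z)=j\le n$, then $w(z)\ge\frac12y^{j/2}t(z)$. For $n/2<j\le n$ we therefore have
$$
j!\,W_j\le K^{O(1)}n^jy^{-j/2}\le n^{j/2}K^{O(1)}(\log K)^{-\eta n/4}.
$$
It suffices to take $n$ near a large constant multiple of $\log K/(\eta\log_2K)$.
\end{proof}

\section{The GCD sum: large primes}\label{sec:large}

Let $y_1\le P<T$, and let $I$ be the set of primes in $(P,\min(P^2,T)]$, so that $\sum_{p\in I}1/p\le1$. We will prove~\eqref{wick} with
\begin{equation}\label{nk}
n=1000k,\qquad k=\Big\lceil\frac{C_1\log K}{\log P}+(\log K)^{3/4}\Big\rceil.
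\end{equation}
Note that $(\log K)^{3/4}\le n\le\log K$. Also $P^k\ge K^{C_1}$ and $P^k\ge n^{C_1n/1000}$. We choose $C_1$ so large that
\begin{equation}\label{large}
P^k\ge(Kn^n)^{C_2},
\end{equation}
where $C_2$ is a sufficiently large absolute constant.

Let $\mathcal X_i$ be the set of products of $i$ primes from $I$, repetitions being allowed. From $\sum_in^i\sum_{x\in\mathcal X_i}1/x=\prod_{p\in I}(1-n/p)^{-1}$ and $\sum_{p\in I}1/p\le1$ we get
\begin{equation}\label{Xi}
\sum_{x\in\mathcal X_i}\frac1x\le\min\big(1,e^{2n}n^{-i}\big).
\end{equation}

We need three lemmas. The first connects nearby elements of $S$ through a small number of intermediate points. Its proof uses the familiar halving argument on a tree; compare the use of valuation trees in~\cite{pz}.

\begin{lemma}\label{lem:hub}
Put $D=n^{60}$. For $v\in S$ and $0\le i\le n$ there is a set $\mathcal C_i(v)$ of at most $D^i$ positive rationals $\xi$, each with $v/\xi$ composed of primes in $I$ and $\Omega(v/\xi)=i$, such that the following holds. If $v,w\in S$, and $v/w$ is composed of primes in $I$ with $\Omega(v/w)=j\le n$, then there is a $\xi\in\mathcal C_i(v)\cap\mathcal C_{j-i}(w)$ for some $i$. For this $\xi$ we have $t(v/w)=t(v/\xi)t(w/\xi)$.
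\end{lemma}

\begin{proof}
Attach to a positive rational $\xi$ the vector $(\ord_p\xi)_{p\in I}$. Let $V$ be the set of integer vectors at $\ell^1$-distance at most $n$ from the vector of some element of $S$. By Lemma~\ref{lem:str} (iv),
$$
\log|V|\le2d^5+n\log(2T+1)\le D/3.
$$
Suppose that the vector of $\xi$ lies in $V$. Call $p\in I$ \emph{light} for $\xi$ if, among the vectors in $V$ which agree with that of $\xi$ at all smaller primes, at most half also agree with it at $p$. There are at most $\log|V|/\log2$ light primes. A \emph{move} replaces $\xi$ by $\xi p^{\pm1}$ with $p$ light for $\xi$, so there are at most $D$ moves. Let $\mathcal C_i(v)$ consist of the $\xi$ with $\Omega(v/\xi)=i$ which can be reached from $v$ in $i$ moves.

The least prime at which two vectors in $V$ differ is light for at least one of them. Starting from $v$ and $w$, we can therefore always move one of the two numbers so as to decrease $\Omega$ of their ratio by one. After $j$ moves they meet at a point $\xi$. Every $\ord_p\xi$ lies between $\ord_pv$ and $\ord_pw$, which gives the last assertion.
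\end{proof}

The second lemma shows that a positive definite function cannot concentrate on integers with many prime factors. We write $\tau$ for the divisor function.

\begin{lemma}\label{lem:line}
Let $F:\mathbb Z\to[0,1]$ be positive definite, let $2k\le i\le n$ and $U\ge P^{2k}$. Then
$$
\sum_{x\in\mathcal X_i,\ x\le U}F(x)\ll e^{2n}(\log U)\Big(n^{2k-i}\sum_{1\le x\le U}\tau(x)F(x)+UP^{-k}\Big).
$$
\end{lemma}

\begin{proof}
Write $F(x)=\int e(x\theta)\,d\mu(\theta)$ with a positive measure $\mu$ of mass at most $1$. For $m\in\mathbb N$ and $V\ge1$ we have
\begin{equation}\label{fejer}
\sum_{|x|\le V}F(mx)\asymp V\mu\{\theta:\|m\theta\|\le1/V\}.
\end{equation}
For the upper bound, majorize $1_{[-1,1]}$ by a Schwartz function with Fourier transform supported in $[-1,1]$ and use Poisson summation. For the lower bound, insert the Fej\'er weights of order $\lceil V/4\rceil$.

Each $x$ in the lemma is a product $x_1x_2$ with $x_1\in\mathcal X_k$ and $x_2\in\mathcal X_{i-k}$. We split the values of $x_2$ into $O(\log U)$ ranges $(U_2/2,U_2]$ with $U_2\le UP^{-k}$, and let $x_1$ run over all integers up to $U_1=2U/U_2$. By~\eqref{fejer} one range contributes $O(\int U_1|\mathcal N(\theta)|\,d\mu)$, where
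$$
\mathcal N(\theta)=\{x_2\in\mathcal X_{i-k}\cap(U_2/2,U_2]:\ \|x_2\theta\|\le1/U_1\}.
$$
Assume that $\mathcal N(\theta)$ is not empty, and consider the lattice points $(x,u)$ in the parallelogram $|x|\le U_2$, $|x\theta-u|\le1/U_1$. If they are not collinear, their number is $O(U_2/U_1)$ by Pick's theorem, and $U_1|\mathcal N(\theta)|\ll UP^{-k}$.

Otherwise they are multiples of one primitive vector $(m,u)$ with $m\ge1$. Then $m$ divides every element of $\mathcal N(\theta)$, and $\|m\theta\|\le2m/(U_1U_2)=m/U$. If $m>P^k$, we again have $U_1|\mathcal N(\theta)|\ll UP^{-k}$. If $m\le P^k$, then $m$ is a product of at most $k$ primes from $I$, and~\eqref{Xi} gives $|\mathcal N(\theta)|\le e^{2n}n^{2k-i}U_2/m$. By~\eqref{fejer} the contribution of this last case is
$$
\ll e^{2n}n^{2k-i}\sum_{m\le P^k}\frac Um\,\mu\Big\{\|m\theta\|\le\frac mU\Big\}\ll e^{2n}n^{2k-i}\sum_{m\le P^k}\ \sum_{|x|\le U/m}F(mx).
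$$
In the double sum, the terms with $x=0$ give at most $P^k\le UP^{-k}$, and the others at most $2\sum_{x\le U}\tau(x)F(x)$.
\end{proof}

The third lemma shows that $S$ rarely contains a dilate of many reciprocals.

\begin{lemma}\label{lem:recip}
Let $P^{2k}\le U\le T^n$. For a positive rational $m$ let $\rho(m)$ be the number of integers $x\in(U/2,U]$ with $m/x\in S$. Then $\rho(m)\ge U^{29/30}$ for at most $NU^{-5/4}$ values of $m$.
\end{lemma}

\begin{proof}
For distinct integers $x_1,x_2,x_3\in(U/2,U]$ put
$$
z=\frac{1/x_1-1/x_2}{1/x_1-1/x_3}=\frac{x_3(x_2-x_1)}{x_2(x_3-x_1)}.
$$
The common factor in the last fraction divides
$$(x_1,x_2)\,(x_1,x_3)\,(x_2,x_3)\,(x_2-x_1,x_3-x_1).$$
Call the triple \emph{generic} if these four numbers are at most $U^{1/8}$ and $|x_2-x_1|\ge U^{7/8}$. All but $O(U^{23/8})$ triples are generic, and generic triples satisfy $\frac12U^{11/8}\le H(z)\le U^2\le H_0$.

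Suppose that $\rho(m)\ge U^{29/30}$. By Lemma~\ref{lem:str} (iii), one translate of some $B_j-B_j$ contains $m/x$ for at least $K^{-O(1)}U^{29/30}$ values of $x$. Since $29/10>23/8$, it follows from~\eqref{large} that these values form at least $K^{-O(1)}U^{29/10}$ generic triples. For each of them $v=m(1/x_1-1/x_3)$ and $zv$ both lie in $2B_j-2B_j$. By~\eqref{decay}, a given $j$ and a given generic triple arise in this way from at most $K^{O(1)}NU^{-11/8}$ values of $m$. So the number of $m$ is at most $K^{O(1)}NU^{3-11/8-29/10}$, which by~\eqref{large} is at most $NU^{-5/4}$.
\end{proof}

\begin{lemma}\label{lem:large}
Inequality~\eqref{wick} holds for the value of $n$ in~\eqref{nk}.
\end{lemma}

\begin{proof}
Let $i,i'\ge0$ with $i+i'\le n$. For a positive rational $\xi$ put $g_\xi(v)=g(v)$ if $v\in S$ and $\xi\in\mathcal C_{i+i'}(v)$, and $g_\xi(v)=0$ otherwise. Define
$$
\Phi_{i,i'}(\xi)=\sum_{x\in\mathcal X_i}\sum_{x'\in\mathcal X_{i'}}\frac{g_\xi(\xi x/x')}{\sqrt{xx'}}.
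$$
We claim that, with the $\ell^2$ norm taken over $\xi$,
\begin{equation}\label{Phi}
\|\Phi_{i,i'}\|_2\le(N/K)^{1/2}\,n^{124k-i-i'}.
\end{equation}
Granting this, Lemma~\ref{lem:hub} and the Cauchy--Schwarz inequality give
$$
W_j\le\frac KN\sum_{i_1+i_1'+i_2+i_2'=j}\ \sum_\xi\Phi_{i_1,i_1'}(\xi)\Phi_{i_2,i_2'}(\xi)\le(n+1)^3n^{248k-j}.
$$
So $j!W_j\le n^{250k}=n^{n/4}$ for $j\le n$, which implies~\eqref{wick}.

We turn to~\eqref{Phi}. In a nonzero term of $\Phi_{i,i'}(\xi)$ the integers $x,x'$ are coprime, so they are determined by $\xi$ and $v=\xi x/x'$. Hence
\begin{equation}\label{mass}
\sum_{\xi,x,x'}g_\xi(\xi x/x')\le D^nN,\qquad\sum_{\xi,x,x'}g_\xi(\xi x/x')^2\le D^{i+i'}N/K.
\end{equation}

\emph{Case 1: $i,i'<2k$.} By the Cauchy--Schwarz inequality, \eqref{Xi} and~\eqref{mass} we have $\|\Phi_{i,i'}\|_2^2\le D^{4k}N/K=n^{240k}N/K$, which suffices.

\emph{Case 2: $i'\ge2k$.} Split the values of $x'$ into $n^{O(1)}$ ranges $(U/2,U]$ with $P^{2k}\le U\le T^n$. For one range put $\Sigma(\xi,x)=\sum_{x'}g_\xi(\xi x/x')$. By the Cauchy--Schwarz inequality in $x$, the corresponding part of $\Phi_{i,i'}$ has squared norm at most $(2/U)\sum_{\xi,x}\Sigma(\xi,x)^2$. In the notation of Lemma~\ref{lem:recip} we have
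$$
\Sigma(\xi,x)\le\rho(\xi x),\qquad\sum_{\xi,x:\ \xi x=m}\Sigma(\xi,x)\le D^n\rho(m),
$$
the latter because each $m/x'\in S$ allows at most $D^n$ values of $\xi$. We use~\eqref{mass} when $\rho(\xi x)<U^{29/30}$, and Lemma~\ref{lem:recip} together with $\rho\le U$ otherwise. The squared norm is then at most
$$
\frac2U\big(U^{29/30}D^nN+D^nU^2\cdot NU^{-5/4}\big)\le4D^nNP^{-k/15}.
$$
By~\eqref{large} this is less than $n^{-4n}N/K$, and~\eqref{Phi} follows.

\emph{Case 3: $i\ge2k$ and $i'<2k$.} This time split the values of $x$ into $n^{O(1)}$ ranges $(U/2,U]$ with $P^{2k}\le U\le T^n$, and put $\Sigma(\xi,x')=\sum_xg_\xi(\xi x/x')$. The corresponding part of $\Phi_{i,i'}(\xi)$ is at most $(2/U)^{1/2}\sum_{x'}\Sigma(\xi,x')/\sqrt{x'}$.

Let $f=r_A/N$ on $\mathbb N$. The function $r_A=1_A*1_{-A}$ is positive definite on $\mathbb Q$, so Lemma~\ref{lem:line} applies to $F(x)=r_A(\xi x/x')/N$. Since $e^{2n}\log U=o(n^k)$, it gives $\Sigma\le\Sigma_1+\Sigma_2$, where
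$$
\Sigma_1=n^{3k-i}\sum_{1\le x\le U}\tau(x)f(\xi x/x'),\qquad\Sigma_2=\min\big(\Sigma,\ n^kUP^{-k}\big).
$$
By the Cauchy--Schwarz inequality in $x'$, \eqref{mass} and~\eqref{large}, the contribution of $\Sigma_2$ has squared norm at most $2n^kP^{-k}D^nN\le n^{-4n}N/K$. With $Y=T^n$, the contribution of $\Sigma_1$ is at most
$$
2n^{3k-i}\sum_{1\le x,x'\le Y}\frac{\tau(x)f(\xi x/x')}{\sqrt{xx'}}.
$$
This sum does not exceed the coefficient of $X(\xi)$ in $\overline{\zeta_Y}^{\,2}\zeta_Y\widehat f$. By Parseval's identity, \eqref{zeta} and Lemma~\ref{lem:crude}, its squared norm is at most
$$
\EE\,|\zeta_Y|^6|\widehat f|^2\le(\log K)^{O(1)}\exp\big((\log K)^{3/5}\big)N/K\le n^kN/K.
$$
Adding up the ranges, we get $\|\Phi_{i,i'}\|_2\le(N/K)^{1/2}n^{4k-i}$. As $i'<2k$, this proves~\eqref{Phi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gcd}]
Divide the primes in $(y,T]$ into those in $(y,y_1]$ and $O(\log_2K)$ blocks as above, with $P=y_1,y_1^2,y_1^4,\dots$. Apply Lemma~\ref{lem:moment} to each part, using Lemmas~\ref{lem:mid} and~\ref{lem:large}. In all cases $\sigma\ll1$ and $n\ge(\log K)^{3/4}$. The sum of the numbers $\sqrt n$ is
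$$
\ll_\eta\sum_{i\ge0}\sqrt{\frac{\log K}{2^i\log_2K}}+(\log K)^{3/8}\log_2K\ll\sqrt{\frac{\log K}{\log_2K}}=o(\log\LL(K)).
$$
Hence $\Lambda_T-\Lambda_y\le\eta\log\LL(K)$ outside a set $\mathcal E$ with $\nu(\mathcal E)\le\exp(-\frac12(\log K)^{3/4})$. By H\"older's inequality and Lemmas~\ref{lem:small} and~\ref{lem:crude},
$$
\int e^{\Lambda_T}d\nu\le\LL(K)^\eta\int e^{\Lambda_y}d\nu+\nu(\mathcal E)^{2/3}\Big(\int e^{3\Lambda_T}d\nu\Big)^{1/3}\le\LL(K)^{2+O(\eta)}.
$$
Since $\eta$ was arbitrary, the proposition follows.
\end{proof}

\section{The extremal sets}

We first choose the steps of our progressions. The weights below are of the kind introduced by Bondarenko and Seip~\cite{bs2}, and the use of three exponents for each prime follows~\cite{bt}. The exponent obtained is twice the one in Lemma~\ref{lem:gcd}, because the kernel has a factor close to $2/\sqrt p$ where the GCD kernel has $1/\sqrt p$.

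\begin{lemma}\label{lem:steps}
For large $M$ there are an integer $Q\le\exp((\log M)^3)$ and a set $\mathcal M$ of divisors of $Q$ such that $M/2<|\mathcal M|\le M$ and
$$
\frac1Q\sum_{q=1}^Q\Big(\sum_{m\in\mathcal M}\frac{(m,q)}{\sqrt m}\Big)^2\ge M\LL(M)^{4\sqrt2-o(1)}.
$$
\end{lemma}

\begin{proof}
Let $\kappa(m,m')$ be the mean value over $q$ of $(m,q)(m',q)/\sqrt{mm'}$. This kernel is nonnegative and positive semidefinite, and it factors over the primes. Considering only the $q$ divisible by $p^i$, we find
$$
\kappa(p^i,p^i)\ge1,\qquad\kappa(p^i,p^{i+1})\ge u_p:=(2-1/p)/\sqrt p.
$$
Let $\kappa'\le\kappa$ be the product kernel whose factor at $p$ is $1$, $u_p$ or $0$ according as $|\ord_p(m/m')|$ is $0$, $1$ or larger.

Fix $0<\eta<1$. Put $P=\log M\log_2M$, let $p$ run over the primes in $(eP,P\log M]$, and write $\ell_p=\log(p/P)$. By the prime number theorem
$$
\sigma:=\sum_p\frac1{p\ell_p}\sim\frac{\log_3M}{\log_2M},\qquad\sum_p\frac{1+\log\ell_p}{p\ell_p^2}\ll\frac1{\log_2M}.
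$$
Define $\beta>0$ by $2\beta^2\sigma=(1-\eta)\log M$, and put $a_p=\beta/(\ell_p\sqrt p)$. Uniformly in $p$ we have $a_p=o(1)$, $u_p=o(a_p)$ and $\log a_p^{-2}=\ell_p+2\log\ell_p+O(\log_4M)$. Therefore
\begin{equation}\label{entropy}
2\sum_pa_p^2\log a_p^{-2}\sim2\beta^2\sigma=(1-\eta)\log M.
\end{equation}
For $m\mid\prod p^2$ let
$$
b(m)=\prod_p\frac{a_p^{|\ord_pm-1|}}{(1+2a_p^2)^{1/2}},
$$
so that $\sum b(m)^2=1$. Then
$$
G:=\sum_{m,m'}b(m)b(m')\kappa'(m,m')=\prod_p\Big(1+\frac{4a_pu_p}{1+2a_p^2}\Big)=e^{(8+o(1))\beta\sigma},
$$
that is, $G=\LL(M)^{4\sqrt{2(1-\eta)}+o(1)}$.

Choose the pair $m,m'$ at random, with probability $b(m)b(m')\kappa'(m,m')/G$. The events $\ord_pm\ne1$ are independent and have probabilities $(2+o(1))a_p^2$. By~\eqref{entropy}, the variable $\log b(m)^{-2}$ has mean $(1-\eta+o(1))\log M$ and variance $O(\log M\log_2M)$. By Chebyshev's inequality and symmetry, at least half of $G$ comes from pairs with $b(m),b(m')\ge M^{-1/2}$.

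At most $M$ integers $m$ have $b(m)\ge M^{-1/2}$. Sort them into $O(\log M)$ classes on each of which $b$ varies by a factor of at most $2$. By the triangle inequality for the seminorm defined by $\kappa$, one class $\mathcal M$ satisfies
$$
\sum_{m,m'\in\mathcal M}\kappa(m,m')\gg|\mathcal M|\,G/(\log M)^2.
$$
Replacing $\mathcal M$ by $\mathcal M\cup p\cdot\mathcal M$ for a new prime $p\in(P\log M,2P\log M]$ doubles $|\mathcal M|$ and at least doubles the left-hand side. After $O(\log M)$ such steps we have $M/2<|\mathcal M|\le M$. The least common multiple $Q$ of $\mathcal M$ satisfies $\log Q\ll P\log M$. Finally let $\eta$ tend to zero slowly.
\end{proof}

The next proposition contains the lower bound in Theorem~\ref{th2}, and so completes the proof of that theorem.

\begin{proposition}\label{prop:lower}
Let $N\ge\exp((\log K)^4)$ and $J=\log K$. There is a set $A$ of $N$ integers with $E(A)\le N^3/K$ and
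$$
\mes\big\{\alpha:\ R_2([-1/J,1/J],\alpha,A)\ge J\big\}\ge\frac{\LL(K)^{2-o(1)}}K.
$$
\end{proposition}

\begin{proof}
Fix $\eta>0$ and apply Lemma~\ref{lem:steps} with $M=\sqrt K\LL(K)^{1+\eta}$. Then $\LL(M)^{\sqrt2}=\LL(K)^{1+o(1)}$. Put $L=\lfloor N/|\mathcal M|\rfloor$. Let $A$ be the union of the blocks $x_m+m\cdot\{1,\dots,L\}$, $m\in\mathcal M$, and of $N-L|\mathcal M|$ blocks consisting of one point. We place the blocks so far apart that in every solution of $a_1+a_2=a_3+a_4$ the two sides use the same blocks. The difference sets of the blocks with steps $m$ and $m'$ share at most $2L/H(m/m')$ nonzero elements. By Lemma~\ref{lem:gcd},
$$
E(A)\le2N^2+4L^3\sum_{m,m'\in\mathcal M}t(m/m')\le2N^2+\frac{N^3}{M^2}\LL(K)^{2+o(1)}\le\frac{N^3}K.
$$

The set $\mathcal M$ meets $O((\log M)^3)$ dyadic intervals. By the triangle inequality there is an $m_0$ such that the $Q$-periodic function
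$$
G(q)=\sum_{m\in\mathcal M,\ m_0/2<m\le m_0}(m,q)
$$
has mean square at least $m_0M\LL(K)^{4-o(1)}$. Put
$$
\delta=\frac1{Jm_0NL},\qquad\vartheta=\frac{L^2}{4JN},
$$
and call $q\in\mathbb N$ \emph{admissible} if $q\le\vartheta G(q)$. Suppose that $\|\alpha-u/q\|\le\delta$ with $q$ admissible. If $m\le m_0$ and $1\le\ell\le L/2$ is a multiple of $q/(m,q)$, then $\|m\ell\alpha\|\le1/(JN)$. The block with step $m$ contains at least $L$ ordered pairs with difference $\pm m\ell$. Hence
$$
R_2([-1/J,1/J],\alpha,A)\ge\frac LN\Big(\frac{LG(q)}{2q}-|\mathcal M|\Big)\ge2J-1\ge J.
$$

It remains to measure the set of these $\alpha$. In a residue class modulo $Q$ the admissible $q$ are those up to $U=\vartheta G(q)$, and $U\ge\vartheta\ge N/K^2\ge Q^2$. Their sum is therefore of order $U^2/Q$. Consequently
$$
\Delta:=\delta\sum_{q\text{ admissible}}q\ge\delta\vartheta^2m_0M\LL(K)^{4-o(1)}=\frac{\LL(K)^{4-o(1)}}{M^2}=\frac{\LL(K)^{2-2\eta-o(1)}}K.
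$$
Next we use the inequality
$$
\frac{\varphi(q)}q\ge\frac{\varphi(Q)}Q\Big(1-\sum_{p\mid q,\ p\nmid Q}\frac1p\Big)
$$
for Euler's function. Over the $q\in(U/2,U]$ in a residue class, the inner sum has average at most $\sum_pp^{-2}+O(QU^{-1}\log_2U)\le1/2$. Since $\varphi(Q)/Q\gg1/\log K$, it follows that $\delta\sum\varphi(q)\gg\Delta/\log K$, the sum being over admissible $q$.

Let $Z=\sum\chi_{u/q,\delta}$, summed over the reduced fractions in $[0,1)$ with admissible denominator. We have shown that $\int Z\gg\Delta/\log K$, and Lemma~\ref{lem:overlap} gives $\int Z^2\le2\Delta+4\Delta^2$. By the Cauchy--Schwarz inequality
$$
\mes\{Z>0\}\gg\min(\Delta,1)/(\log K)^2.
$$
Letting $\eta$ tend to zero slowly finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th1}}

Assume~\eqref{series} with $c>2$, and fix a rational $\rho>1$. For large $j$ choose $N_j\in(\rho^j,\rho^{j+1}]$ so as to minimize $\LL(K_{N_j})^c/K_{N_j}$. Then $\sum_j\LL(K_{N_j})^c/K_{N_j}<\infty$, and in particular $K_{N_j}\to\infty$. Apply Theorem~\ref{th2} to $A_{N_j}$ with $K=\min(K_{N_j},(\log N_j)^2)$. The resulting bounds are summable in $j$. By the Borel--Cantelli lemma, almost every $\alpha$ satisfies $R_2([-s,s],\alpha,A_{N_j})\to2s$ for all rational $s>0$, and hence by monotonicity for all $s>0$. For $N_j\le N\le N_{j+1}$ we have
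\begin{align*}
\rho^{-2}R_2\big([-\rho^{-2}s,\rho^{-2}s],\alpha,A_{N_j}\big)&\le R_2\big([-s,s],\alpha,A_N\big)\\
&\le\rho^2R_2\big([-\rho^2s,\rho^2s],\alpha,A_{N_{j+1}}\big).
\end{align*}
So all limit points of $R_2([-s,s],\alpha,A_N)$ lie in $[2s\rho^{-4},2s\rho^4]$. Letting $\rho\to1$ proves the metric pair correlation property.

The function $\LL(x)^c/x$ is eventually decreasing for each $c$, and $\LL(\log N)$ grows faster than every power of $\log_2N$. Therefore~\eqref{threshold} with a given exponent implies~\eqref{series} with every smaller exponent. This gives the second assertion. It also shows that for the last assertion it is enough to construct, for each $0<c<2$, an example satisfying~\eqref{threshold}.

As in Bourgain's appendix to~\cite{all}, we concatenate finite examples. For $j\ge j_0$, where $j_0$ is large, apply Proposition~\ref{prop:lower} with $N=2^j$ and $K=j\LL(j)^c$. We obtain sets $B_j$ of size $2^j$ and numbers $J_j\to\infty$ such that
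$$
\mathcal E_j=\big\{\alpha\in\mathbb R/\mathbb Z:\ R_2([-1/J_j,1/J_j],\alpha,B_j)\ge J_j\big\}
$$
has measure at least $1/j$. Choose positive integers $n_j$ inductively, and put $\mathcal E_j'=\{\alpha:n_j\alpha\in\mathcal E_j\}$. By Fej\'er's lemma we can take $n_j$ so large that $\mes(U\cap\mathcal E_j')\ge\mes(U)/(2j)$ for every $U$ in the finite algebra generated by the earlier sets $\mathcal E_i'$. For each $j_1$, the set of $\alpha$ lying in no $\mathcal E'_j$ with $j\ge j_1$ then has measure at most $\prod_{j\ge j_1}(1-1/(2j))=0$. Thus almost every $\alpha$ lies in infinitely many $\mathcal E_j'$.

Translate the sets $n_j\cdot B_j$ so that they consist of positive integers and each lies to the right of its predecessor. Let $\{a(x)\}_{x\ge1}$ list their union in increasing order. If $a(N)$ belongs to the block with index $j>j_0$, then $2^{j-1}\le N<2^{j+1}$. The triangle inequality in $L^4$ gives
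$$
E(A_N)\le\Big(\sum_{j_0\le i\le j}E(B_i)^{1/4}\Big)^4\ll\frac{2^{3j}}{j\LL(j)^c},
$$
which is~\eqref{threshold}. Finally let $s>0$, let $\alpha\in\mathcal E_j'$ with $J_j\ge2/s$, and let $a(N)$ be the last element of the block with index $j$. Counting only pairs inside this block, we obtain
$$
R_2\big([-s,s],\alpha,A_N\big)\ge\tfrac12R_2\big([-s/2,s/2],n_j\alpha,B_j\big)\ge J_j/2.
$$
So for almost all $\alpha$ the upper limit is infinite for every $s>0$. \qed

\end{document}
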